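\documentclass[12pt,a4paper]{amsproc}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{corollary}[theorem]{\bf Corollary}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F_p}
\newcommand{\m}{\mathfrak m}
\newcommand{\aug}{\mathfrak a}
\newcommand{\cc}{\mathfrak c}
\newcommand{\Hom}{\operatorname{Hom}}

\title[Engel elements in profinite groups]{Engel elements in profinite\\ and residually finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a profinite group, or more generally a compact group, generated by finitely many left Engel elements is nilpotent. Thus the left Engel elements of a compact group form its Hirsch--Plotkin radical.

We also show that a residually finite group generated by $m$ left $n$-Engel elements is nilpotent of class bounded in terms of $m$ and $n$ only.

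Applications are given to verbal subgroups, to groups generated by involutions and to fixed points of coprime automorphisms.
\end{abstract}

\maketitle

\section{Introduction}

Compact groups in this paper are Hausdorff, and profinite groups are the totally disconnected ones. Unless otherwise stated, subgroups of such groups are closed and generation is topological. We write $[g,x]=g^{-1}x^{-1}gx$ and
$$[g,_0x]=g,\qquad [g,_{n+1}x]=[[g,_nx],x].$$
An element $x$ of a group $G$ is (left) \emph{Engel} if for each $g\in G$ we have $[g,_nx]=1$ for some $n$. If the same $n$ works for all $g$, then $x$ is \emph{$n$-Engel}, and we also call $x$ a \emph{bounded} Engel element. The \emph{Hirsch--Plotkin radical} $HP(G)$ is the largest locally nilpotent normal abstract subgroup of $G$. It need not be closed when $G$ is compact.

All elements of $HP(G)$ are Engel, and a basic problem of the theory is to decide when the converse holds. It holds in finite groups by a theorem of Baer \cite{Baer} and in linear groups by a theorem of Gruenberg \cite{Gr}. It fails in residually finite groups: in the Grigorchuk group the Engel elements do not even form a subgroup \cite{Bar}. In arbitrary groups it fails for bounded Engel elements, as follows from the negative solution of the Burnside problem for large exponents $2^e$ \cite{Iv}.

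When \emph{all} elements are Engel, Zelmanov's work on the restricted Burnside problem \cite{Z0,Z1,Z2} leads to the following results. The first is due to Wilson and Zelmanov \cite{WZ} for profinite groups and to Medvedev \cite{Med} in general. The second is due to Wilson \cite{W}.

\begin{theorem}\label{known}
A compact group in which every element is Engel is locally nilpotent. So is a residually finite group in which every element is $n$-Engel.
\end{theorem}

Many later papers deal with groups in which only some elements are known to be Engel. These may be powers or commutators \cite{BS,STT}, or fixed points of automorphisms \cite{AS,ASS,MS}. Recall that a finite group $A$ acts \emph{coprimely} on a profinite group $G$ if $G$ is an inverse limit of finite groups of order prime to $|A|$, and write $A^{\#}=A\setminus\{1\}$. Acciarri and Silveira \cite{AS} proved the following theorem.

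\begin{theorem}\label{AS}
Let $q$ be a prime and let an elementary abelian group $A$ of order $q^2$ act coprimely on a profinite group $G$. If for all $a\in A^{\#}$ every element of $C_G(a)$ has a power that is Engel in $G$, then $G$ is locally virtually nilpotent.
\end{theorem}

The central step in its proof is to show that a certain pro-$p$ group generated by finitely many Engel elements is nilpotent. This is done by Zelmanov's theorem, which requires two things of the associated Lie algebra: a polynomial identity, and the ad-nilpotency of all commutators in the generators. The automorphisms serve to supply both. Other results have hypotheses playing the same role. For example, in \cite{BMTT} a residually finite group is shown to be locally nilpotent if it satisfies a law and is generated by a commutator-closed set of bounded Engel elements. The results we know without hypotheses of this kind concern small Engel length, such as the theorem of Jabara and Traustason \cite{JT} on $3$-Engel elements of odd order.

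Our main result is that no additional hypothesis is needed. Baer's theorem holds in every compact group.

\begin{theorem}\label{main}
A compact group generated by finitely many Engel elements is nilpotent. Consequently, the set of Engel elements of any compact group $G$ coincides with $HP(G)$.
\end{theorem}

There is also a quantitative version.

\begin{theorem}\label{main2}
For any positive integers $m,n$ there is a number $c(m,n)$ such that every residually finite group generated by $m$ elements that are $n$-Engel is nilpotent of class at most $c(m,n)$. Consequently, the bounded Engel elements of any residually finite group form a locally nilpotent normal subgroup.
\end{theorem}

The proof gives no explicit value of $c(m,n)$. Our first application is a compact form of the Baer--Suzuki theorem.

\begin{corollary}\label{suzuki}
An element $x$ of a compact group $G$ belongs to $HP(G)$ if and only if $\langle x,x^g\rangle$ is nilpotent for every $g\in G$.
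\end{corollary}

The next statement was known for powers of multilinear commutator words \cite{STT}.

\begin{corollary}\label{words}
Let $w$ be an arbitrary group word. The groups $G$ in which all $w$-values are $n$-Engel and the verbal subgroup $w(G)$ is locally nilpotent form a variety. It contains every residually finite group in which all $w$-values are $n$-Engel.
\end{corollary}

We also obtain a form of the restricted Burnside theorem for $2$-groups in which only the orders of products of two involutions are restricted.

\begin{corollary}\label{inv}
Let $D$ be a normal set of involutions in a finite group such that $(ab)^{2^e}=1$ for all $a,b\in D$. Then any $m$ elements of $D$ generate a subgroup of order bounded in terms of $m$ and $e$.
\end{corollary}

Finally, in the quantitative counterpart of Theorem \ref{AS} proved in \cite{AS}, Engel elements can be replaced by products of Engel elements of arbitrary length.

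\begin{corollary}\label{coprime}
Let $q$ be a prime and let an elementary abelian group $A$ of order $q^2$ act coprimely on an $m$-generated finite group $G$. Suppose that for all $a\in A^{\#}$ the $d$th power of every element of $C_G(a)$ is a product of $n$-Engel elements of $G$. Then $G$ has a nilpotent normal subgroup whose index and class are bounded in terms of $m,n,q$ and $d$.
\end{corollary}

The proofs of Theorems \ref{main} and \ref{main2} do not use Zelmanov's theorem or Theorem \ref{known}. We work instead in a just infinite quotient $R$ of the completed group algebra of a pro-$p$ group. Differentiating an Engel identity gives a linear relation with coefficients in $R$. The right-hand coefficients of such relations form a two-sided ideal, which must be open, and so a certain bimodule is finitely generated on each side. A dimension count then shows that either the group is linear, or its commutators lie very deep in $R$. Both cases can be handled directly.

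Several ingredients are classical. Passing to an identity of least degree is the standard opening in the theory of generalized identities, and the independence argument in Lemma \ref{hom} is modelled on Martindale's \cite{Mar}. Moving one variable across an identity is familiar from Razmyslov's estimates for varieties of Lie algebras \cite{Raz}. Evaluating identities on abelian normal sections is also a standard device; see \cite{W}, and the recent proof by Peng and Yang that periodic profinite groups have finite exponent \cite{PY}.

In Section 2 we collect the facts on algebras and bimodules that will be needed. Section 3 contains the analysis of just infinite quotients. Theorems \ref{main} and \ref{main2} are proved in Section 4, and the corollaries in Section 5.

We use without special reference Baer's theorem that a finite group generated by Engel elements is nilpotent. We also use the following consequence of Baire's category theorem. If $x$ is an Engel element of a profinite group $G$, then every open subgroup of $G$ contains a coset $gU$ of an open normal subgroup $U$ such that, for some $n\geq1$, we have $[gu,_nx]=1$ for all $u\in U$.

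\section{Associated algebras and bimodules}

We begin with two known results. The first is Gruenberg's theorem \cite{Gr}.

\begin{theorem}\label{gruenberg}
The Engel elements of a linear group over a field lie in its Hirsch--Plotkin radical.
\end{theorem}

In particular, a compact group that is linear as an abstract group and is generated by finitely many Engel elements has a dense nilpotent subgroup, and so is nilpotent. A pro-$p$ group $K$ with $[K,K]\leq K^{p^2}$ is powerful, so the next statement follows from \cite[Theorems 3.13 and 7.19]{DDMS}.

\begin{theorem}\label{powerful}
If a finitely generated pro-$p$ group has an open subgroup $K$ with $[K,K]\leq K^{p^2}$, then it is linear over $\mathbb Q_p$.
\end{theorem}

Let $G$ be a pro-$p$ group generated by $x_1,\dots,x_m$, and let $\aug$ be the augmentation ideal of the completed group algebra $\F[[G]]$. Let $R$ be a nonzero quotient of $\F[[G]]$ by a closed ideal. We denote by $\m$ the image of $\aug$ and by $X_i$ the image of $x_i-1$. Then
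$$R/\m=\F,\qquad \m=\sum_iX_iR=\sum_iRX_i,$$
and the powers of $\m$ form a base of open neighbourhoods of $0$. Dimensions are taken over $\F$.

All modules and bimodules over $R$ are profinite, submodules are closed, and homomorphisms are continuous. If $P$ is a left module, then $\m P=\sum X_iP$ is closed. By Nakayama's lemma, any finite set spanning $P$ modulo $\m P$ generates $P$. If $P$ is finitely generated, then so is every open submodule, since it contains some $\m^sP$. The same remarks apply to right modules.

An infinite bimodule is \emph{just infinite} if all its nonzero sub-bimodules are open. Such a bimodule has no nonzero finite sub-bimodules. We call $R$ just infinite if it is just infinite as a bimodule over itself.

Every infinite bimodule that is finitely generated on the left has a just infinite quotient. Indeed, if the union of a chain of sub-bimodules has open closure $Q$, then some member of the chain covers the finite space $Q/\m Q$ and hence equals $Q$. So Zorn's lemma applies to the sub-bimodules that are not open.

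\begin{lemma}\label{hom}
Suppose that $R$ is just infinite. Let $P$ be a bimodule that is finitely generated both as a left and as a right module, and let $M$ be a just infinite quotient of $P$. If the space $\Hom(P,M)$ of bimodule homomorphisms is infinite, then $R$ embeds in a matrix algebra over $\F[[t]]$.
\end{lemma}

\begin{proof}
Let $P$, and hence $M$, be generated by $r$ elements on each side. Suppose that $f_1,\dots,f_s\in\Hom(P,M)$ are such that the image $Q$ of the map $(f_1,\dots,f_s)\colon P\to M^s$ has finite codimension $e$. We claim that $s\leq r^2$.

Let $M'$ be an open sub-bimodule of $M$, and let $\cc$ be the annihilator of the left module $M/M'$. An element of $R$ lies in $\cc$ as soon as it kills $r$ generators of the \emph{right} module $M/M'$. Thus $\dim R/\cc\leq r\dim M/M'$. The image of $Q$ in $(M/M')^s$ is an $r$-generated left $R/\cc$-module, whence
$$s\dim M/M'-e\leq r\dim R/\cc\leq r^2\dim M/M'.$$
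Since $\dim M/M'$ can be arbitrarily large, the claim follows.

Choose such a family with $s$ maximal, and let $K$ be the kernel of $P\to Q$. Let $f\in\Hom(P,M)$. If $f(K)\neq0$, then $f(K)$ is open and $f$ can be added to the family. Hence $f(K)=0$. It follows that $\Hom(Q,M)$ is infinite.

Choose an open sub-bimodule $M_1$ of $M$ with $M_1^s\subseteq Q$. A homomorphism $Q\to M$ vanishing on $M_1^s$ has finite image, so it is zero. Therefore $\Hom(M_1,M)$ is infinite. On the other hand, $\Hom(M_1,M/\m M_1)$ is finite. So there is a nonzero homomorphism $\theta\colon M_1\to\m M_1$.

We have $\theta^iM_1\subseteq\m^iM_1$, so $M_1$ is a module over $\F[[t]]$ with $t$ acting as $\theta$. The image of $\theta$ is open. Hence its kernel is not open, and is therefore zero. Thus $M_1$ is a free $\F[[t]]$-module of finite rank, on which $R$ acts linearly from the left. Since $M_1$ is infinite and finitely generated as a left $R$-module, the kernel of this action is not open. So the action is faithful.
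\end{proof}

For the rest of this section assume that $R$ is just infinite, and replace $G$ by its image in $R$. Thus $G$ is an infinite subgroup of $1+\m$ whose span is dense in $R$. For a normal subgroup $H$ of $G$, let $I_H$ be the closed ideal generated by $H-1$. If $H\neq1$, then $I_H$ is open, and Nakayama's lemma shows that
$$I_H=R(H-1)=(H-1)R.$$
Writing $I=I_H$, we then form the graded algebra
$$B=B(H)=\bigoplus_{i\geq0}B_i,\qquad B_i=I^i/I^{i+1}.$$
Each $B_i$ is finite and nonzero, and $\m$ acts nilpotently on $B$ from either side.

The map $h\mapsto(h-1)+I^2$ is a homomorphism from $H$ to the additive group of $B_1$. It commutes with conjugation by $G$, and we denote its image by $V_H$. The algebra $B$ is generated by $B_0$ and $V_H$. Since $B_0$ is spanned by the image of $G$, we have $B_0W=WB_0$ for every subspace $W$ of $B$ invariant under conjugation by $G$. If $u\in1+I^i$ and $v\in1+I^j$ are elements of $G$ and $i,j\geq1$, then
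\begin{equation}\label{comm}
[u,v]-1\equiv(u-1)(v-1)-(v-1)(u-1)\pmod{I^{i+j+1}}.
\end{equation}

Finally, put $H_{(0)}=H$ and $H_{(i+1)}=[H_{(i)},G]H_{(i)}^{\,p}$. The image of $H_{(i)}$ in $V_H$ is $[V_H,_iG]$. The subgroups $G_{(i)}$ are open, and
\begin{equation}\label{series}
[H,G_{(i)}]\leq H_{(i+1)}.
\end{equation}
To see this, let $E_i$ consist of the elements $g$ with $[H_{(s)},g]\leq H_{(s+i)}$ for all $s$. Then $E_1=G$, and the usual commutator identities give $[E_i,G]E_i^p\leq E_{i+1}$ for $i\geq1$. So $G_{(i)}\leq E_{i+1}$.

\section{Just infinite quotients}

Throughout this section $R$ is just infinite and $G$ is identified with its image in $R$, as above. We assume that the generators $x_1,\dots,x_m$ are Engel in $G$. Our aim is the following result.

\begin{proposition}\label{key}
The group $G$ has an open normal subgroup $G_0$ with the following property. If $1\neq h\in G_0$ and $H$ is the normal closure of $h$ in $G$, then
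$$(h-1)^s\notin I_H^{s+1}\qquad\text{for all }s\geq1.$$
\end{proposition}

We first turn the Engel condition into a linear relation.

\begin{lemma}\label{relation}
Let $x\in\{x_1,\dots,x_m\}$ and $X=x-1$. There are an open normal subgroup $U$ of $G$, a nonzero element $\phi\in R$, and finitely many elements $a_\nu\in\m^2$, $b_\nu\in R$ such that the equality
$$Xv\phi=\sum_\nu a_\nu vb_\nu$$
holds in $I_H/I_H^2$ for all normal subgroups $H$ of $G$ contained in $U$ and all $v\in V_H$. The same is true with left and right interchanged.
\end{lemma}

\begin{proof}
If $X\in\m^2$, there is nothing to prove. Otherwise $S=\F\oplus\F X\oplus\m^2$ is a subalgebra of $R$. Let $\mathcal F$ be the free product of the $\F$-algebras $S$ and $\F[y,y^{-1}]$. For $F\in\mathcal F$ and $g\in G$, the substitution $y\mapsto g$ gives an element $F(g)\in R$. Call $F$ an \emph{identity} if it vanishes on some open subgroup of $G$.

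Define a homomorphism $\rho\colon\mathcal F\to M_2(\F[t])$ by
$$\rho(\m^2)=0,\qquad\rho(X)=e_{12},\qquad\rho(y)=1+te_{21},$$
where the $e_{ij}$ are the matrix units. Let $d(F)$ be the exponent of the largest power of $t$ dividing $\rho(F)$, with $d(F)=\infty$ if $\rho(F)=0$.

There is an identity with $d(F)$ finite. Indeed, by Baire's theorem there are $g_0\in G\cap(1+\m^2)$ and $n$ such that $F=[g_0y,_nx]-1$ is an identity. If a matrix $Y$ of determinant $1$ has lower left entry $c$, then direct multiplication shows that $[Y,1+e_{12}]$ has lower left entry $c^2$. Since $\rho(g_0)=1$, the lower left entry of $\rho(F)$ is $t^{2^n}$.

Now choose an identity $F$ with $d(F)$ as small as possible. In each monomial of $F$, repeatedly apply $y=1+(y-1)$ or $y^{-1}=1-(y-1)y^{-1}$ to the leftmost occurrence of $y^{\pm1}$ not yet treated. As $F(1)=0$, we obtain
\begin{equation}\label{split}
F=(y-1)F_0+X(y-1)F_1+\sum_\nu s_\nu(y-1)F'_\nu,\qquad s_\nu\in\m^2,
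\end{equation}
for some $F_0,F_1,F'_\nu\in\mathcal F$. Then $\rho(F)=te_{21}\rho(F_0)+te_{11}\rho(F_1)$. Hence $d(F_0)<d(F)$ or $d(F_1)<d(F)$, and so one of $F_0,F_1$ is not an identity. Take an open normal subgroup $U\leq G\cap(1+\m^2)$ on which $F$ vanishes. Fix $g\in U$ such that $\phi_0=gF_0(g)$ and $\phi_1=gF_1(g)$ are not both zero.

Let $H\leq U$ be normal in $G$, let $h\in H$ and put $z=h-1$. We have
$$hg=g+zg,\qquad(hg)^{-1}\equiv g^{-1}-g^{-1}z\pmod{I_H^2}.$$
So for each $E\in\mathcal F$ the difference $E(hg)-E(g)$ is congruent modulo $I_H^2$ to a finite sum of terms $azb$, where $a,b\in R$ depend only on $E$ and $g$. Apply this to $F_0$, $F_1$ and the $F'_\nu$ in \eqref{split}. Since $g-1\in\m^2$, we get
$$0=F(hg)-F(g)\equiv z\phi_0+Xz\phi_1+\sum_\nu a_\nu zb_\nu\pmod{I_H^2},$$
where $a_\nu\in\m^2$ and $b_\nu\in R$ do not depend on $H$ or $h$. If $\phi_0=0$, this is the required relation with $\phi=\phi_1$. If $\phi_0\neq0$, multiply on the left by $X$ and take $\phi=\phi_0$.

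For the last assertion, argue in the same way with the rightmost occurrences of $y^{\pm1}$.
\end{proof}

Fix an open normal subgroup $U$ that works in Lemma \ref{relation} for all the generators and for both sides. We now put all the elements $v$ together. Consider the Cartesian product of bimodules
$$\prod_{(H,v)}I_H/I_H^2,$$
taken over all pairs in which $H\leq U$ is a nontrivial normal subgroup of $G$ and $v\in V_H$. Let $\zeta$ be the element whose $(H,v)$-coordinate is $v$, and let $N$ be the closed sub-bimodule generated by $\zeta$.

The group $G$ acts continuously on the product by permuting the coordinates:
$$(g*\xi)_{(H,v)}=\xi_{(H,v^g)}.$$
This is an action by \emph{bimodule automorphisms}, and
\begin{equation}\label{star}
g*\zeta=g^{-1}\zeta g.
\end{equation}
In particular $N$ is invariant. We extend the action $*$ to $\F[[G]]$.

\begin{lemma}\label{fg}
The left module $\m N$ and the right module $N\m$ are finitely generated.
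\end{lemma}

\begin{proof}
For each $i$ put
$$J_i=\{u\in R: X_i\zeta u\in\m^2N\}.$$
This is a closed right ideal, and it is nonzero by Lemma \ref{relation}. Let $u\in J_i$ and $g\in G$. The submodule $\m^2N$ is invariant under $*$, so \eqref{star} gives $X_ig^{-1}\zeta gu\in\m^2N$. Since $X_ig^{-1}-X_i\in\m^2$, it follows that $gu\in J_i$. Thus $J_i$ is a two-sided ideal, and is therefore open.

Now $N=\zeta R+\m N$, whence $\m N=\sum_iX_i\zeta R+\m^2N$. So $\m N/\m^2N$ is finite, and Nakayama's lemma applies. The argument for $N\m$ is symmetric.
\end{proof}

\begin{lemma}\label{deep}
There is a positive integer $j$ such that
\begin{equation}\label{D}
\m\,I_{H_{(j)}}\,\m\subseteq I_H^2
\end{equation}
for all normal subgroups $H$ of $G$ contained in $U$.
\end{lemma}

\begin{proof}
We must show that $\m[V_H,_jG]\m=0$ in $I_H/I_H^2$. This is clear if $G$ is nilpotent. So by Theorem \ref{gruenberg} we may assume that $R$ does not embed in a matrix algebra over $\F[[t]]$.

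Put $N_i=\aug^i*N$. The $(H,v)$-coordinate of $(g_1-1)\cdots(g_i-1)*\zeta$ is $[v,g_1,\dots,g_i]$. Hence it suffices to prove that $\m N_j\m=0$ for some $j$. Let $r$ bound the numbers of generators of the two modules in Lemma \ref{fg}.

\smallskip
\emph{Step 1. There are open ideals $\cc$ of arbitrarily large codimension that are generated by $r$ elements as right ideals.}

Take $1\neq h\in U\cap(1+\m^2)$, let $H$ be its normal closure and put $I=I_H$. The bimodule $I/I^2$ is generated by the class of $h-1$, so it is a homomorphic image of $N$. Thus $I\m/I^2$ is an $r$-generated right module. Since $I^2\subseteq I\m^2$, Nakayama's lemma shows that $\cc=I\m$ is an $r$-generated right ideal. Its codimension tends to infinity as $h$ tends to $1$.

\smallskip
\emph{Step 2. Some factor $N_i/N_{i+1}$ is finite.}

The bimodule $N_i/N_{i+1}$ is generated by the classes of finitely many elements $\epsilon*\zeta$ with $\epsilon\in\aug^i$. By \eqref{star},
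$$g^{-1}(\epsilon*\zeta)g-\epsilon*\zeta=\epsilon(g-1)*\zeta\in N_{i+1}.$$
So these classes commute with $G$, and hence with $R$. A bimodule generated by one element commuting with $R$ is a quotient of $R$, so it is finite or isomorphic to $R$.

Suppose that all the factors $N_i/N_{i+1}$ are infinite, and put $P=N/N_{r+1}$. Then $P$ has a finite series whose factors are finite or isomorphic to $R$, with $s\geq r+1$ factors of the latter kind. Lifting generators of these $s$ factors, we obtain a free left submodule $Q$ of rank $s$ and of finite codimension in $P$. In particular $P/\m P$ is finite, and $\m^fP\subseteq Q$ for some $f\geq1$.

Let $\cc$ be as in Step 1. Then $\cc\m^fP\subseteq\cc Q$, and $\m P$ is an $r$-generated left module. Therefore
\begin{align*}
s\dim R/\cc=\dim Q/\cc Q&\leq\dim P/\cc\m^fP\\
&\leq\dim P/\m P+r\dim R/\cc\m^f\\
&\leq\dim P/\m P+r\dim R/\cc+r^2\dim R/\m^f.
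\end{align*}
As $s>r$, this is impossible when $\dim R/\cc$ is large.

\smallskip
\emph{Step 3. Conclusion.}

Choose $i$ as in Step 2, and now put $P=\m N_i\m$. As a left module, $P$ is a sum of finitely many homomorphic images of $\m N$, so it is finitely generated. Likewise it is finitely generated on the right. Moreover, $P=\sum_{a,b}X_aN_iX_b$ and $\aug*P=\m N_{i+1}\m$. So $P/(\aug*P)$ is finite.

Suppose that $P$ is infinite, and let $M$ be a just infinite quotient bimodule of $P$. By Lemma \ref{hom}, the nonzero space $\Hom(P,M)$ is finite. The pro-$p$ group $G$ acts on this space through the action $*$ on $P$, with closed stabilizers. Hence it fixes a nonzero homomorphism. This homomorphism vanishes on $\aug*P$, so its image is a nonzero finite sub-bimodule of $M$, a contradiction.

Thus $P$ is finite. Then $\m N_j\m=\aug^{j-i}*P=0$ for large $j$.
\end{proof}

Fix $j$ as in Lemma \ref{deep}. Next we remove the two outer factors in \eqref{D}, at the cost of taking cubes.

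\begin{lemma}\label{cube}
There is an integer $l\geq j$ such that
\begin{equation}\label{DD}
I_{H_{(l)}}^{\,3}\subseteq I_H^{\,4}
\end{equation}
for all normal subgroups $H$ of $G$ contained in $U\cap G_{(l)}$.
\end{lemma}

\begin{proof}
We may assume that $H\neq1$. Work in $B=B(H)$ and put $W_i=[V_H,_iG]$. We need to show that $W_l^3=0$. If $R$ is commutative, then $W_1=0$. So assume that $R$ is not commutative, and choose $c\geq1$ such that $\m^c$ lies in the closed ideal generated by all $gh-hg$ with $g,h\in G$. Set $e=c+2$ and $l=j+e$.

Write $W=W_j$, so that $\m W\m=0$ by \eqref{D}. For $v\in W$, $g\in G$ and $a,b\in\m$ we have
$$v^g-v=(g^{-1}-1)v+v(g-1),\qquad av^g=ag^{-1}v,\qquad v^gb=vgb.$$
By induction, the first equality gives
\begin{equation}\label{LR}
W_l\subseteq\m^eW+W\m^e.
\end{equation}

Let $C\subseteq B_2$ be the span of all $a(vw-wv)b$ with $a,b\in\m$ and $v,w\in W$. Fix $v,w\in W$ and put $u=vw$. Modulo $C$,
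$$ag^{-1}ub=av^gwb\equiv awv^gb=awvgb\equiv augb.$$
Applying this twice, we get
$$au\,gh\,b\equiv ag^{-1}h^{-1}ub=a(hg)^{-1}ub\equiv au\,hg\,b\qquad(g,h\in G).$$
The set $\{\lambda\in R:\m u\lambda\m\subseteq C\}$ is a closed right ideal. The first congruence shows that it is stable under left multiplication by $G$, and the second shows that it contains all $gh-hg$. So it contains $\m^c$. Thus
\begin{equation}\label{C1}
\m W^2\m^{c+1}\subseteq C.
\end{equation}

By \eqref{comm}, the element $vw-wv$ is the class of $k-1$ for some $k\in[H_{(j)},H]$. Since $H\leq G_{(l)}$, we have $k\in H_{(l+j)}$ by \eqref{series}. Applying \eqref{D} to the normal subgroup $H_{(l)}$, we obtain $\m(k-1)\m\subseteq I_{H_{(l)}}^2$. Therefore
\begin{equation}\label{C2}
C\subseteq B_0W_l^2.
\end{equation}

Put $Y=\m^2W^2\m^{e}$. Using \eqref{C1}, \eqref{C2}, \eqref{LR} and $\m W\m=0$, we find
$$Y\subseteq\m C\m\subseteq\m W_l^2\m\subseteq\m^{e+1}W^2\m^{e+1}\subseteq\m Y.$$
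Since $\m$ acts nilpotently, $Y=0$.

Finally, write $W'=\m^eW$ and $W''=W\m^e$. We have $W'W'=W''W''=0$ and $W'W''\subseteq Y=0$. Every product of three factors, each equal to $W'$ or $W''$, contains one of these three products. Hence $W_l^3=0$ by \eqref{LR}.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{key}}]
Set $G_0=U\cap G_{(3l)}$. Let $1\neq h\in G_0$, let $H$ be its normal closure, and write $I=I_H$ and $B=B(H)$. We must show that the class $z$ of $h-1$ in $B_1$ is not nilpotent.

If $K\leq H$ is normal in $G$, then $[K,H]\leq K_{(3l)}$ by \eqref{series}. So \eqref{D} and three applications of \eqref{DD} give
\begin{equation}\label{two}
\m\,I_{[K,H]}\,\m\subseteq I_K^2,\qquad
I_{[K,H]}^{\,27}\subseteq I_{K_{(2l)}}^{\,36}\subseteq I_{K_{(l)}}^{\,48}\subseteq I_K^{\,64}.
\end{equation}

Let $L_i\subseteq B_i$ be the span of the Lie commutators of weight $i$ in elements of $V_H$. By \eqref{comm} we have $I_{\gamma_i(H)}\subseteq I^i$, and $L_i$ consists of classes of elements of $\gamma_i(H)-1$. The first inclusion in \eqref{two}, with $K=\gamma_4(H)$, shows that $I\,I_{\gamma_5(H)}I\subseteq I^8$. Thus
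\begin{equation}\label{L5}
B_1L_5B_1=0.
\end{equation}
The second, with $K=\gamma_{i-1}(H)$, shows that $I_{\gamma_i(H)}^{27}\subseteq I^{64(i-1)}$. If $i\geq2$, then $64(i-1)>27i$. So all elements of $L_i$ are nilpotent for $i\geq2$.

Since the components $B_i$ are finite and nonzero, Zorn's lemma gives a homogeneous ideal of $B$ that is maximal subject to containing no $B_i$. Denote by bars the images in the quotient $\bar B$. Every nonzero homogeneous ideal of $\bar B$ contains $\bar B_i$ for all large $i$. Hence a product of nonzero homogeneous ideals is nonzero. By \eqref{L5} it follows that $\bar L_5=0$.

Let $i$ be the largest integer with $\bar L_i\neq0$. The finite space $\bar L_i$ is invariant under $G$ and commutes elementwise with $\bar V_H$. So its elements commute with each other, and $\bar B\bar L_i=\bar L_i\bar B$ is a nonzero homogeneous ideal. If $\bar L_i$ were spanned by nilpotent elements, this ideal would be nilpotent, which is impossible. Therefore $i=1$. As $L_1=V_H$ is spanned by the conjugates of $z$, we conclude that $z$ is not nilpotent.
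\end{proof}

\section{Proof of Theorems \ref{main} and \ref{main2}}

We deal first with pro-$p$ groups.

\begin{proposition}\label{prop}
A pro-$p$ group generated by finitely many Engel elements is nilpotent.
\end{proposition}

\begin{proof}
Let $G$ be generated by Engel elements $x_1,\dots,x_m$. Call a triple $(g,x,n)$ \emph{good} if $g\in G$, $x\in\{x_1,\dots,x_m\}$, $n\geq1$, and there is an open normal subgroup $U$ such that $[gu,_nx]=1$ for all $u\in U$. For such a triple put $c_i=[g,_ix]$ and
$$\delta(g,x,n)=(x-c_1)(x-c_2)\cdots(x-c_n)\in\F[[G]].$$

By a \emph{normal section in $U$} we mean a quotient $K/K_0$, where $K_0\leq K\leq U$ are normal subgroups of $G$. If such a section is elementary abelian, it is a right $\F[[G]]$-module. For $v\in K$ we have $[gv,x]=c_1(v^{-1})^{c_1}v^x$. By induction, $[gv,_nx]\equiv c_nv^{\delta(g,x,n)}$ modulo $K_0$. Hence $\delta(g,x,n)$ annihilates every elementary abelian normal section in $U$.

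Let $\mathfrak d$ be the closed ideal of $\F[[G]]$ generated by the elements $\delta(g,x,n)$ for all good triples.

\smallskip
\emph{Step 1. The ideal $\mathfrak d$ is open.}

Otherwise $\F[[G]]/\mathfrak d$ has a just infinite quotient $R$. Let $\bar G$ be the image of $G$ in $R$, and let $G_0\leq\bar G$ be given by Proposition \ref{key}. The group $G_0$ is torsion-free, because $(h-1)^q=h^q-1$ whenever $q$ is a power of $p$. Let $x\in\bar G$ be the image of one of the generators, and put $X=x-1$.

Suppose that $x$ has infinite order. Choose a power $q$ of $p$ such that $h=x^q\in G_0$. Let $H$ be the normal closure of $h$ and put $I=I_H$, so that $X^q=h-1\in I$. By Baire's theorem there is a good triple for our generator in which the image of $g$ lies in the open normal subgroup $\bar G\cap(1+I^4)$. The images of all the $c_i$ lie in that subgroup too. Thus in $R$ we have a relation
$$(X-\epsilon_1)\cdots(X-\epsilon_n)=0,\qquad\epsilon_i\in I^4.$$

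Multiply this by a power of $X$ so that the total number of factors is a multiple $qs$ of $q$, and expand. We see that $X^{qs}$ is a linear combination of words, each having $\tau\geq1$ factors from $I^4$ and $qs-\tau$ factors $X$. The latter form $\tau+1$ possibly empty runs, and a run of length $a$ belongs to $I^{\lfloor a/q\rfloor}$. Since
$$4\tau+\frac{qs-\tau}{q}-(\tau+1)\geq s+2\tau-1\geq s+1,$$
each word belongs to $I^{s+1}$. Hence $(h-1)^s\in I^{s+1}$, contrary to Proposition \ref{key}.

So $x$ has finite order, say $q$. Suppose that $[u,x]\neq1$ for some $u\in G_0$. Since $x$ is Engel, there is a largest $i\geq1$ for which $c=[u,_ix]\neq1$. Put $v=[u,_{i-1}x]$. Then $v^x=vc$ and $c^x=c$, so $v=v^{x^q}=vc^q$. This is impossible, as $c$ lies in the torsion-free group $G_0$.

Thus every generator of $\bar G$ has finite order and centralizes the open subgroup $G_0$. By Schur's theorem the derived subgroup of $\bar G$ is finite, and therefore so is $\bar G$. This contradicts the fact that $R$ is infinite.

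\smallskip
\emph{Step 2. The group $G$ is linear.}

By Step 1 we have $\aug^c\subseteq\mathfrak d$ for some $c$. Finitely many of the elements $\delta(g,x,n)$ generate $\mathfrak d$ modulo $\aug^{c+1}$. By Nakayama's lemma, the closed ideal they generate contains $\aug^c$. So there is an open normal subgroup $U$ such that $\aug^c$ annihilates every elementary abelian normal section in $U$. The open normal subgroup $K_1=U\cap(1+\aug^c)$ centralizes all these sections.

Let $K$ be the Frattini subgroup of $K_1$. If $T$ is an abelian normal section in $U$ of exponent dividing $p^2$, then $K_1$ centralizes $T/T^p$ and $T^p$. So $K_1$ induces an elementary abelian group of automorphisms of $T$, and $K$ centralizes $T$.

Now let $\tilde G$ be a finite quotient of $G/K^{p^2}$ and $\tilde K$ the image of $K$. Choose $T$ maximal among the abelian subgroups of $\tilde K$ that are normal in $\tilde G$. Since $\tilde G$ is a $p$-group, $C_{\tilde K}(T)=T$. By the previous paragraph, $T=\tilde K$. Hence $[K,K]\leq K^{p^2}$, and $G$ is linear by Theorem \ref{powerful}.

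\smallskip
It now follows from Theorem \ref{gruenberg} that $G$ is nilpotent.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main2}}]
Let $\Gamma$ be the abstract group with generators $a_1,\dots,a_m$ and relations $[w,_na_i]=1$ for all $i$ and all words $w$ in the generators. By continuity, the images of the $a_i$ are $n$-Engel in the pro-$p$ completion of $\Gamma$. By Proposition \ref{prop} this completion is nilpotent, say of class $c_p$.

Consider the finitely generated abelian groups $Q_i=\gamma_i(\Gamma)/\gamma_{i+1}(\Gamma)$. If $Q_i\neq pQ_i$, then $\Gamma$ has a finite $p$-quotient of class $i$, because finitely generated nilpotent groups are residually finite. Thus $Q_i=pQ_i$ for $i>c_p$.

In particular $Q_{c_2+1}$ is finite, of order $e$, say. Since $Q_{i+1}$ is a homomorphic image of $Q_i\otimes Q_1$, we have $eQ_i=0$ for all $i>c_2$. Let $c(m,n)$ be the largest of the numbers $c_p$ with $p$ dividing $2e$. For $i>c(m,n)$ we get $Q_i=eQ_i=0$. So every nilpotent quotient of $\Gamma$ has class at most $c(m,n)$. All finite quotients of $\Gamma$ are nilpotent by Baer's theorem, and the first assertion follows.

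Let $x,y$ be $n$-Engel elements of a residually finite group $G$, and let $g\in G$. The subgroup $\langle x,y,x^g,y^g\rangle$ has class at most $c(4,n)$, and it contains both $xy^{-1}$ and $[g,xy^{-1}]$. Hence $xy^{-1}$ is $(c(4,n)+1)$-Engel. Thus the bounded Engel elements form a subgroup. It is clearly normal, and it is locally nilpotent by the first assertion.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
Let $G$ be generated by Engel elements $x_1,\dots,x_m$. Suppose first that $G$ is profinite. By Baer's theorem, $G$ is the Cartesian product of its Sylow subgroups $P_p$. Each $P_p$ is generated by the projections of the $x_i$, so it is nilpotent by Proposition \ref{prop}.

By Baire's theorem there are an open normal subgroup $U$, an integer $n$ and elements $g_i$ such that $[g_iu,_nx_i]=1$ for all $u\in U$ and all $i$. If $p$ does not divide $|G:U|$, then each coset $g_iU$ projects onto $P_p$. For such $p$ the projections of the $x_i$ are $n$-Engel in $P_p$, and Theorem \ref{main2} shows that $P_p$ has class at most $c(m,n)$. Only finitely many primes remain, so $G$ is nilpotent.

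Now let $G$ be compact, with identity component $G^0$. The image $K$ of $G$ under a finite-dimensional unitary representation is nilpotent by Theorem \ref{gruenberg}. So its identity component $K^0$ is a torus. The finite group $K/K^0$ acts unipotently on the character lattice of $K^0$, and hence trivially. Thus $K^0$ is central in $K$. By the Peter--Weyl theorem, $G^0$ is central in $G$. The profinite group $G/G^0$ is nilpotent, and therefore so is $G$.

Finally, let $G$ be any compact group. By what we have proved, the normal abstract subgroup generated by the Engel elements is locally nilpotent. So it lies in $HP(G)$. Conversely, if $x\in HP(G)$ and $g\in G$, then $x$ and $[g,x]$ generate a nilpotent subgroup, so $x$ is Engel.
\end{proof}

\section{Proof of the corollaries}

\begin{proof}[{\bf Proof of Corollary \ref{suzuki}}]
The condition is clearly necessary. If it holds, then $x$ is Engel, since $[g,x]\in\langle x,x^g\rangle$. Now apply Theorem \ref{main}.
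\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{words}}]
Consider the laws saying that all $w$-values are $n$-Engel and that, for each $m$, any $m$ of them generate a subgroup of class at most $c(m,n)$. In a group $G$ satisfying these laws, $w(G)$ is locally nilpotent.

Conversely, suppose that all $w$-values in $G$ are $n$-Engel, and that either $G$ is residually finite or $w(G)$ is locally nilpotent. In both cases any finitely many $w$-values generate a residually finite subgroup. So the laws hold in $G$ by Theorem \ref{main2}.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{inv}}]
Let $a\in D$ and let $g$ be any element of the group. Then $[g,a]=a^ga$ is inverted by $a$, whence
$$[g,_{e+1}a]=[g,a]^{(-2)^e}=1.$$
By Theorem \ref{main2}, any $m$ elements of $D$ generate a subgroup of class at most $c(m,e+1)$. A nilpotent group of bounded class generated by $m$ involutions has bounded order.
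\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{coprime}}]
Let $K$ be the subgroup generated by all $n$-Engel elements of $G$. It is characteristic and nilpotent. For $a\in A^{\#}$, the centralizer $C_{G/K}(a)=C_G(a)K/K$ has exponent dividing $d$. By the theorem of Khukhro and Shumyatsky \cite{KS}, the exponent of $G/K$ is then bounded in terms of $d$ and $q$. By the solution of the restricted Burnside problem \cite{Z0,Z1}, the index of $K$ is bounded in terms of $m$, $d$ and $q$.

Hence $K$ is generated by a bounded number $m'$ of elements. By the Burnside basis theorem, each Sylow subgroup of $K$ is generated by at most $m'$ projections of $n$-Engel elements. So $K$ has class at most $c(m',n)$.
\end{proof}

We close with a remark, not used above, which explains why no appeal to Zelmanov's theorem was necessary: Lemmas \ref{fg} and \ref{hom} have graded analogues that yield the graded form of that theorem. Let $\mathcal A$ be an infinite-dimensional graded associative algebra over a field, generated by a finite set $Y$ of elements of degree one. Suppose that a nonzero multilinear associative polynomial vanishes on the Lie algebra $L$ generated by $Y$. The assertion is that some commutator in $Y$ is not nilpotent.

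We may assume that every nonzero homogeneous ideal of $\mathcal A$ has finite codimension, so that $\mathcal A$ is prime. An identity of least degree gives a homogeneous $\phi\neq0$ such that $z\phi=\sum a_\nu zb_\nu$ for all $z\in L$, with the $a_\nu$ of positive degree. Replacing $z$ by $[z,y]$ for $y\in Y$ shows that such elements $\phi$ span a two-sided ideal. Hence the maps $z\mapsto\sum azb$ from $L$ to $\mathcal A$ form a finitely generated left module, say with $r$ generators.

If homogeneous elements $z_1,\dots,z_s\in L$ are independent over the extended centroid $Z$ of $\mathcal A$, then by Martindale's lemma evaluation at these elements maps this module onto a subspace of finite codimension in $\mathcal A^s$. Comparing dimensions degree by degree gives $s\leq r$. Thus $ZL$ is finite-dimensional over $Z$. If all commutators in $Y$ were nilpotent, then $Z\mathcal A$ would be finite-dimensional as well, and Jacobson's theorem on weakly closed nil sets would force $Y$ to generate a nilpotent algebra, a contradiction.

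\end{document}
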